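# Skew fractional Brownian motion is well posed for every $H<1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong existence and path-by-path uniqueness for the scalar equation $dX_t=b_t(X_t)\,dt+dW_t$, where $W$ is a fractional Brownian motion of any Hurst index $H\in(0,1)$ and $b$ is a function or signed measure in a scaling-subcritical Morrey class. This covers every finite signed measure when $H<1/2$, and so settles the uniqueness problem for skew fractional Brownian motion. It also covers $b\in L^q_tL^p_x$ whenever $H/p+1/q<1-H$, including every bounded Borel drift when $H>1/2$.

## 1. Introduction

### 1.1 The problem and previous results

Skew fractional Brownian motion is the solution of
$$X_t=x+\beta L^X_t(0)+W_t,\tag{1.1}$$
where $W$ is a fractional Brownian motion (fBm) of Hurst index $H$ and $L^X$ is the occupation density of $X$. The drift is thus $\beta\delta_0$. The Brownian case $H=1/2$ is critical for scaling and was solved by Harrison and Shepp [HS]. Well-posedness has been expected for all $H<1/2$. The best previous results are as follows.

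- Catellier and Gubinelli [CG] proved path-by-path uniqueness for drifts in $C^\alpha$, $\alpha>1-\frac1{2H}$. This covers (1.1) for $H<1/4$. Anzeletti, Richard and Tanré [ART] obtained strong well-posedness at $H=1/4$.
- Butkovsky, Lê and Mytnik [BLMy] proved weak existence for all $H<1/2$, and strong uniqueness for $H<(\sqrt{13}-3)/2\approx0.303$. They posed the remaining range as an open problem.
- Butkovsky and Mytnik [BM] proved weak uniqueness for drifts in $C^\alpha$, $\alpha>\frac12-\frac1{2H}$, $H\le 1/2$, and derived one-dimensional strong uniqueness results from it. For (1.1) their condition reads $H<1/3$.

To our knowledge, not even uniqueness in law was known for $1/3\le H<1/2$.

There is a parallel gap for functions $b\in L^q_tL^p_x$, where subcriticality in dimension one means $H/p+1/q<1-H$. Following [NO, CG, GG], Butkovsky, Lê and Matsuda [BLMa] recently proved path-by-path uniqueness for $H<1/2$ under additional conditions needed for Girsanov's theorem. For time-independent drifts on $\mathbb R$ they need $p>2H/(1-H)$, so $L^1$ is covered only for $H<1/3$. They leave $H>1/2$ open. In that range the general theory requires Hölder continuous drifts [NO, CG], and uniqueness for $b=\operatorname{sign}$ was proved only recently by Sönmez and Mishura [SM].

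We close both gaps in dimension one.

### 1.2 Results

Let $W$ be a real fBm on $[0,1]$, with completed natural filtration $(\mathcal F_t)$. For $a\in[0,1]$ and a signed Radon measure $\nu$ on $\mathbb R$, put
$$\|\nu\|_a=\sup_{y\in\mathbb R,\ 0<\ell\le1}\ell^{a-1}|\nu|([y,y+\ell]).$$
Thus $\|\nu\|_1\le|\nu|(\mathbb R)$, and $\|f\|_{1/p}\le\|f\|_{L^p}$ for a function $f$. For $q\in(1,\infty]$, let $\mathfrak B$ be the space of measurable families $b=(b_t)_{t\in[0,1]}$ of signed Radon measures with
$$\|b\|:=\big\|\,t\mapsto\|b_t\|_a\,\big\|_{L^q(0,1)}<\infty .$$
Our standing assumption is the subcriticality condition
$$H(1+a)<\kappa:=1-1/q.\tag{S}$$

Let $\rho_\varepsilon$ be the centred Gaussian density with standard deviation $\varepsilon$. Let $\mathcal V$ be the space of continuous functions of bounded variation on $[0,1]$.

**Definition.** For a given realisation of $W$, a *solution of* $\mathrm{Eq}(x,b)$ is a path $X$ such that $X-W\in\mathcal V$ and
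$$X_t=x+\lim_{\varepsilon\downarrow0}\int_0^t(\rho_\varepsilon*b_r)(X_r)\,dr+W_t,\qquad t\in[0,1].$$

No adaptedness is required. Almost sure uniqueness in this class therefore implies pathwise uniqueness and uniqueness in law.

**Theorem 1.** *Let $H\in(0,1)$, assume (S), and let $b\in\mathfrak B$.*

*(a) For each $x\in\mathbb R$, almost surely $\mathrm{Eq}(x,b)$ has exactly one solution $X^{x,b}$. It is the almost sure uniform limit, as $\varepsilon\downarrow0$, of the classical solutions with drift $\rho_\varepsilon*b$. In particular it is adapted.*

*(b) Almost surely, $\mathrm{Eq}(x,b)$ has a solution for every $x$, and the solution is unique for all but countably many $x$.*

*(c) If $\|b\|,\|\tilde b\|\le L$, then*
$$\sup_{t\le1}\mathbb E\big|X^{x,b}_t-X^{\tilde x,\tilde b}_t\big|\le C(H,a,q,L)\big(|x-\tilde x|+\|b-\tilde b\|\big).$$

The two main consequences can be stated without mollification. As in [BLMy], for a continuous path $X$ set
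$$L^X_t(y)=\limsup_{\varepsilon\downarrow0}\frac1{2\varepsilon}\int_0^t\mathbf 1_{\{|X_r-y|<\varepsilon\}}\,dr .$$

**Corollary 2.** *Let $H<1/2$, let $x\in\mathbb R$, and let $\nu$ be a finite signed measure. Almost surely there is exactly one continuous path $X$ with $\int L_1^X\,d|\nu|<\infty$ and*
$$X_t=x+\int_{\mathbb R}L^X_t(y)\,\nu(dy)+W_t,\qquad t\in[0,1].$$
*It is adapted, and $L^X$ is jointly continuous. In particular, (1.1) is strongly well posed for every $\beta\in\mathbb R$ and every $H<1/2$.*

**Corollary 3.** *Let $H\in(0,1)$, $x\in\mathbb R$ and $p,q\in[1,\infty]$, with $H/p+1/q<1-H$. Let $b$ be a Borel function in $L^q([0,1];L^p(\mathbb R))$. Almost surely there is exactly one continuous path $X$ with $\int_0^1|b(r,X_r)|\,dr<\infty$ and*
$$X_t=x+\int_0^tb(r,X_r)\,dr+W_t,\qquad t\in[0,1].$$
*It is adapted. In particular, this holds for every bounded Borel $b$ and every $H\in(0,1)$.*

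These results are sharp in three respects.

- Corollary 2 fails at $H=1/2$, where (1.1) has no solution from $0$ if $|\beta|>1$ [HS].
- If $H/p>1-H$, weak existence fails for some $b\in L^p(\mathbb R)$ [BLMy].
- Corollary 3 fails in dimension two. For $H>1/2$, Hess-Childs and Rowan [HR] construct bounded drifts there without pathwise uniqueness.

The null set in Theorem 1(a) depends on $x$. We do not claim a continuous flow, which [BLMa] obtain in their range.

### 1.3 Method

Our starting point is the key idea of Gassiat and Mądry [GM]: fBm keeps its regularising effect under adapted perturbations, provided these are measured in variation. Their proof uses the random controls of [ABLM]. Their uniqueness argument then needs a Lipschitz averaged drift, which for $\delta_0$ their estimate provides only when $H<1/4$. We avoid Lipschitz continuity in three steps.

1. We bound the first moment of the Jacobian of a smooth equation in terms of $\|b\|$ alone (Section 3). The estimate closes because the Jacobian is positive in dimension one.
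2. We prove a version of the Gassiat–Mądry principle that holds simultaneously for *all* perturbations in $\mathcal V$, adapted or not. Its error is proportional to the local variation and to the local occupation of the drift (Section 4).
3. This gives a pathwise comparison between the drift $b$ and the drifts $b\pm\eta g$, for a suitable $g\ge0$. By step 1, the resulting barriers are $O(\eta)$ apart in mean (Section 5).

The union bound over discretised paths, and the use of open sets in Section 6, go back to Davie [D]. Cameron–Martin shifts are the classical source of Bismut-type gradient bounds, and [SM] combine them with monotonicity for the sign drift. The proofs below use only standard facts from analysis and Gaussian measure theory.

## 2. Preliminaries

Write $\mathbb E_s=\mathbb E[\,\cdot\mid\mathcal F_s]$ and $\langle y\rangle=(1+|y|)^{1/2}$, so that $\langle y+z\rangle\le\langle y\rangle\langle z\rangle$. For $A\in\mathcal V$, let $|A|_{s,t}$ be the total variation on $[s,t]$. A subset of $\mathcal V$ is *bounded* if $|A_0|+|A|_{0,1}$ is bounded on it.

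Let $P(y)=1/(\pi(1+y^2))$ be the Poisson kernel. Fix a real even Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-1,1]$, and put $\psi=2\varphi(2\,\cdot)-\varphi$. For any kernel $\chi$ other than $\rho$ and any integer $k\ge0$, write $\chi_k=2^k\chi(2^k\cdot)$. Then $\psi_k=\varphi_{k+1}-\varphi_k$.

For Schwartz $\chi$ and $u\in L^1$ we have
$$|\chi_k*\nu|\le C_\chi P_k*|\nu|,\qquad P_k*|\nu|\le C2^{ak}\|\nu\|_a,\qquad\|u*\nu\|_a\le\|u\|_{L^1}\|\nu\|_a.\tag{2.1}$$
The second bound follows by cutting $\mathbb R$ into intervals of length $2^{-k}$. Since $P(y+z)\le2(1+z^2)P(y)$ and $|\chi'|\le C_\chi P$, for $|y-y'|\le2^{-k}$ we have
$$P_k*|\nu|(y')\le CP_k*|\nu|(y),\qquad|\chi_k*\nu(y')-\chi_k*\nu(y)|\le C_\chi2^k|y-y'|\,P_k*|\nu|(y).\tag{2.2}$$
Finally, for $0<\sigma\le1$ and integers $m\ge0$,
$$\|\partial^m\rho_\sigma*\nu\|_\infty\le C_m\sigma^{-a-m}\|\nu\|_a,\qquad\|\rho_\sigma*\psi_k*\nu\|_\infty\le C_m(2^k\sigma)^{-m}\sigma^{-a}\|\nu\|_a.\tag{2.3}$$
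The first bound follows by cutting $\mathbb R$ into intervals of length $\sigma$. It implies the second: $\hat\psi$ vanishes near $0$, so $\psi$ is the $m$-th derivative of a Schwartz function.

**Lemma 4.** *Let $0\le s<r\le1$.*

*(i) There is a centred Gaussian variable $\xi$, with standard deviation $0<\tau\le C(r-s)^{-H}$, such that*
$$\mathbb E_sG(W+z)=\mathbb E_s\big[G(W)\,e^{z\xi-z^2\tau^2/2}\big]\tag{2.4}$$
*for every constant $z\in\mathbb R$ and every bounded measurable functional $G$ depending only on the path on $[r,1]$.*

*(ii) Given $\mathcal F_s$, the variable $W_r$ is Gaussian with deterministic standard deviation in $[c(r-s)^H,1]$.*

*Proof.* Fix $\chi\in C_c^\infty(0,1)$ with integral $1$. Put $u(t)=(r-s)^{-1}\chi\big(\frac{t-s}{r-s}\big)$ and
$$h(t)=\int_0^tu=\frac1{2\pi}\int\hat u(\lambda)\frac{e^{i\lambda t}-1}{i\lambda}\,d\lambda .$$
Then $h=0$ on $[0,s]$ and $h=1$ on $[r,1]$. The spectral representation of fBm reads
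$$\mathbb E\Big|\sum_jc_jW_{t_j}\Big|^2=c_H\int\Big|\sum_jc_j(e^{i\lambda t_j}-1)\Big|^2|\lambda|^{-1-2H}\,d\lambda .$$
By scaling, $\int|\hat u|^2|\lambda|^{2H-1}d\lambda=C(r-s)^{-2H}$. The Cauchy–Schwarz inequality therefore gives
$$\Big|\sum_jc_jh(t_j)\Big|\le C(r-s)^{-H}\Big\|\sum_jc_jW_{t_j}\Big\|_{L^2}.$$
By the Riesz theorem there is $\xi$ in the closed linear span of $W$ with $\mathbb E[\xi W_t]=h(t)$ for all $t$ and $\tau=\|\xi\|_{L^2}\le C(r-s)^{-H}$.

Apply the Cameron–Martin formula to the shift $zh$. This shift does not change the path on $[0,s]$, and $G(W+zh)=G(W+z)$. This proves (2.4).

For (ii), $\xi$ is independent of $\mathcal F_s$, so $1=\mathbb E[\xi(W_r-\mathbb E_sW_r)]\le\tau\|W_r-\mathbb E_sW_r\|_{L^2}$. The upper bound follows from $\|W_r\|_{L^2}\le1$. ∎

## 3. Stability in mean for smooth drifts

Call $f\in\mathfrak B$ a *smooth drift* if $f_t\in C^2_b(\mathbb R)$ for almost every $t$ and $\int_0^1\|f_t\|_{C_b^2}\,dt<\infty$. If $b\in\mathfrak B$ and $0<\varepsilon\le1$, then $\rho_\varepsilon*b$ is a smooth drift, and $\|\rho_\varepsilon*b\|\le\|b\|$.

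In this section $C$ depends only on $H,a,q$, while $C_L$ may also depend on $L$. The exponent conjugate to $q$ is $1/\kappa$. By (S) and dominated convergence,
$$\Lambda(\lambda):=\big\|u\mapsto e^{-\lambda u}u^{-H(1+a)}\big\|_{L^{1/\kappa}(0,1)}\longrightarrow0\qquad(\lambda\to\infty).$$

For a smooth drift $f$ and a continuous path $w$, define the flow and its Jacobian by
$$\Phi_{s,t}(y;w)=y+\int_s^tf_r\big(w_r+\Phi_{s,r}(y;w)\big)dr,\qquad J_{s,t}(w)=\exp\int_s^tf_r'\big(w_r+\Phi_{s,r}(0;w)\big)dr .$$
Then $\partial_y\Phi_{s,t}(y;w)=J_{s,t}(w+y)$. The functional $J_{s,t}(w)$ is positive, bounded and jointly continuous, and depends only on $w|_{[s,t]}$. We use the backward transport equation
$$\Phi_{s,t}(y;w)=y+\int_s^tf_r(w_r+y)\,J_{r,t}(w+y)\,dr.\tag{3.1}$$
To verify it, note that for $r<r'\le t$ the flow property gives
$$\Phi_{r,t}(y;w)-\Phi_{r',t}(y;w)=J_{r',t}(w+y)\int_r^{r'}f_u(w_u+y)\,du+O\Big(\Big(\int_r^{r'}\|f_u\|_{C_b^2}du\Big)^2\Big).$$
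Now sum over partitions of $[s,t]$ with mesh tending to zero.

**Proposition 5.** *Let $f$ be a smooth drift with $\|f\|\le L$. For $s\le t$ and any real $\mathcal F_s$-measurable variable $Y$,*
$$\mathbb E_sJ_{s,t}(W+Y)\le C_L\quad\text{a.s.}$$

*Proof.* Approximating $Y$ by discrete variables, we may assume that $Y=y$ is deterministic. Fix $t$ and $\lambda>0$. Let $M$ be the least constant such that, for every $s\le t$ and every $y\in\mathbb R$,
$$\mathbb E_sJ_{s,t}(W+y)\le Me^{\lambda(t-s)}\quad\text{a.s.}$$
It is finite because $J$ is bounded.

For $s<r\le t$, put $G_r(w)=f_r(w_r)J_{r,t}(w)$. Since $J>0$, conditioning first on $\mathcal F_r$ and then using Lemma 4(ii) and (2.3) gives, for every $y$,
$$\mathbb E_s|G_r(W+y)|\le B_r:=CMe^{\lambda(t-r)}(r-s)^{-aH}\|f_r\|_a.\tag{3.2}$$

Take $\xi,\tau$ from Lemma 4(i). We claim that for all $y,z\in\mathbb R$,
$$\big|\mathbb E_sG_r(W+y+z)-\mathbb E_sG_r(W+y)\big|\le C|z|\tau B_r.\tag{3.3}$$
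If $|z|\tau>1/2$, this follows from (3.2). Otherwise, the mean value theorem gives
$$|e^{z\xi-z^2\tau^2/2}-1|\le C|z|\tau\,(e^{\xi/\tau}+e^{-\xi/\tau}).$$
Moreover, (2.4) applied to $|G_r(\cdot+y)|$ gives
$$\mathbb E_s\big[|G_r(W+y)|\,e^{\pm\xi/\tau}\big]=e^{1/2}\,\mathbb E_s\big|G_r(W+y\pm1/\tau)\big|\le e^{1/2}B_r .$$
Applying (2.4) to $G_r(\cdot+y)$ now proves (3.3).

Take difference quotients in $y$ in (3.1), apply $\mathbb E_s$, and use (3.3). Letting $z\to0$ by bounded convergence,
$$\mathbb E_sJ_{s,t}(W+y)\le1+CM\int_s^te^{\lambda(t-r)}(r-s)^{-H(1+a)}\|f_r\|_a\,dr .$$
By Hölder's inequality, $M\le1+CL\Lambda(\lambda)M$. Choose $\lambda$ with $CL\Lambda(\lambda)\le1/2$. Then $M\le2$, and the claim holds with $C_L=2e^\lambda$. ∎

**Proposition 6.** *Let $f,\tilde f$ be smooth drifts of norm at most $L$. Let $X,\tilde X$ be the classical solutions with these drifts, started from $x,\tilde x$. Then*
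$$\sup_{t\le1}\mathbb E|X_t-\tilde X_t|\le C_L\big(|x-\tilde x|+\|f-\tilde f\|\big).$$

*Proof.* We first show that for every smooth drift $g$,
$$\mathbb E\int_0^1|g_r(X_r)|\,dr\le C_L\|g\|.\tag{3.4}$$
Write $X=W+A$. For $u\in C_b^1(\mathbb R)$,
$$u(X_r)=u(W_r+x)+\int_0^ru'(W_r+A_s)f_s(X_s)\,ds .$$
Condition the integrand on $\mathcal F_s$. By Lemma 4(ii) and (2.3),
$$|\mathbb Eu(X_r)|\le C\|u\|_a\Big(r^{-aH}+\int_0^r(r-s)^{-H(1+a)}\,\mathbb E|f_s(X_s)|\,ds\Big).$$
By mollification this extends to bounded continuous $u$, and in particular to $u=|g_r|$.

Put $N(g)=\int_0^1e^{-\lambda r}\mathbb E|g_r(X_r)|\,dr$, which is finite. Fubini's theorem and Hölder's inequality give
$$N(g)\le C\Lambda(\lambda)\|g\|\,(1+N(f)).$$
Choose $\lambda$ with $CL\Lambda(\lambda)\le1/2$. Taking $g=f$ gives $N(f)\le1$, and (3.4) follows.

For $\eta\in[0,1]$, let $X^\eta=W+A^\eta$ have drift $f+\eta(\tilde f-f)$ and initial point $x^\eta=x+\eta(\tilde x-x)$. Let $J^\eta$ be the corresponding Jacobian. Then
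$$\partial_\eta X^\eta_t=(\tilde x-x)J^\eta_{0,t}(W+x^\eta)+\int_0^t(\tilde f_r-f_r)(X_r^\eta)\,J^\eta_{r,t}(W+A^\eta_r)\,dr .$$
In the last factor, $A_r^\eta$ is an $\mathcal F_r$-measurable constant shift. Apply Proposition 5 and (3.4), then integrate in $\eta$. ∎

## 4. Regularisation under all perturbations of bounded variation

By (S), we can fix $\theta\in(0,1/4]$ with
$$(1-\theta)\kappa/H-a\ge1+4\theta.\tag{4.1}$$
From now on, $C$ may also depend on the norm of the drift. The letter $K$ denotes finite constants that may also depend on the realisation of $W$.

**Proposition 7.** *Let $b\in\mathfrak B$ be nonnegative. Almost surely there is $K$ such that, for all $k\ge0$, all $s<t$ and all $A\in\mathcal V$,*
$$\Big|\int_s^t(\psi_k*b_r)(W_r+A_r)\,dr\Big|\le K2^{-\theta k}\Big(\int_s^t(P_k*b_r)(W_r+A_r)\,dr+|A|_{s,t}+2^{-k}\langle A_s\rangle\Big).\tag{4.2}$$

*Proof.* Put $\varepsilon=2^{-k}$, $f_r=\psi_k*b_r$ and $g_r=P_k*b_r$. By (2.1) and Hölder's inequality, for every interval $E\subset[0,1]$,
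$$|f|\le Cg,\qquad\int_E\|g_r\|_\infty\,dr\le C\varepsilon^{-a}|E|^\kappa.\tag{4.3}$$
The first inequality proves (4.2) for any finite set of $k$. It therefore suffices to treat large $k$.

*Step 1: one deterministic perturbation.* Fix an interval $E\subset[0,1]$ and a deterministic Borel function $u$ on $E$. Put $\ell=\varepsilon^{(1-\theta)/H}$ and
$$D_i=\int_{E\cap[i\ell,(i+1)\ell]}f_r(W_r+u_r)\,dr,\qquad0\le i\le1/\ell .$$
By (4.1) and (4.3), $|D_i|\le C\varepsilon^{1+4\theta}$.

For $i\ge1$ and $r\ge i\ell$, the conditional standard deviation of $W_r$ given $\mathcal F_{(i-1)\ell}$ is at least $c\varepsilon^{1-\theta}$. The second bound in (2.3), with $m\ge3/\theta$, gives deterministic numbers $d_i$ such that
$$|\mathbb E_{(i-1)\ell}D_i|\le d_i,\qquad\sum_{i\ge1}d_i\le C\varepsilon^2 .$$

Let $\lambda=\varepsilon^{-1-3\theta}$. For large $k$ we have $\lambda|D_i|\le C\varepsilon^\theta\le1/2$. Let $\Pi$ be either the set of odd indices or the set of positive even indices. The variables $D_j$ with $j\le i-2$ are $\mathcal F_{(i-1)\ell}$-measurable. Successive conditioning therefore gives, for either sign,
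$$\mathbb E\prod_{i\in\Pi}(1\pm\lambda D_i)\le\prod_{i\in\Pi}(1+\lambda d_i)\le C .$$

Let $z\ge1$. By Markov's inequality, all four products are at most $e^z$ outside an event of probability at most $Ce^{-z}$. Since $\log(1+v)\ge v-v^2$ for $|v|\le1/2$, outside that event
$$\Big|\sum_{i\ge1}D_i\Big|\le\lambda\sum_{i\ge1}D_i^2+2z/\lambda\le C\varepsilon^\theta\sum_{i\ge1}|D_i|+2z/\lambda .$$
Also $|D_0|\le C/\lambda$. Hence, with probability at least $1-Ce^{-z}$,
$$\Big|\int_Ef_r(W_r+u_r)\,dr\Big|\le C\varepsilon^\theta\int_Eg_r(W_r+u_r)\,dr+Cz\varepsilon^{1+3\theta}.\tag{4.4}$$
The constants do not depend on $k,E,u,z$.

*Step 2: all step functions on a grid.* Put $\delta=\varepsilon^{1+\theta}$. For $n\ge1$, consider all choices of
$$t_0\le\dots\le t_n\ \text{ in }\ \varepsilon^{3/\kappa}\mathbb Z\cap[0,1],\qquad c_1,\dots,c_n\ \text{ in }\ \delta\mathbb Z\cap[-3\varepsilon^{-6},3\varepsilon^{-6}].$$
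Each choice defines $E=[t_0,t_n)$ and a function $u$ equal to $c_i$ on $[t_{i-1},t_i)$. There are at most $e^{C_0kn}$ choices.

Apply Step 1 with $z=(C_0+1)kn$. Since $\sum_{k,n\ge1}e^{-kn}<\infty$, the Borel–Cantelli lemma applies. Almost surely, for all large $k$, inequality (4.4) holds with this $z$ for every $n$ and every such choice.

*Step 3: arbitrary $A$.* Suppose first that $|A|_{s,t}>\varepsilon^{-2}$ or $|A_s|>\varepsilon^{-6}$. Then the bracket in (4.2) is at least $\varepsilon^{-2}$, while the left side is at most $C\varepsilon^{-1}$. So (4.2) holds.

Otherwise $|A|\le2\varepsilon^{-6}$ on $[s,t]$. Put $s_0=s$, and let $s_i$ be the first time in $[s_{i-1},t]$ at which $|A-A_{s_{i-1}}|=\delta$, or $t$ if there is none. Then $s_n=t$ for some
$$1\le n\le1+|A|_{s,t}/\delta .$$
Choose grid values $c_i$ within $\delta$ of $A_{s_{i-1}}$, and let $\bar u=c_i$ on $[s_{i-1},s_i)$. For large $k$, $|\bar u-A|\le2\delta\le\varepsilon$. By (2.2), for $r\in[s,t)$,
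$$|f_r(W_r+A_r)-f_r(W_r+\bar u_r)|\le C\varepsilon^\theta g_r(W_r+A_r),\qquad g_r(W_r+\bar u_r)\le Cg_r(W_r+A_r).$$

Round each $s_i$ down to a point $t_i$ of the time grid. This produces a pair $(E,u)$ as in Step 2, which agrees with $([s,t),\bar u)$ outside $\bigcup_i[t_i,s_i]$. By (4.3), the rounding changes the integrals of $f$ and $g$ by at most $Cn\varepsilon^2$. Hence
$$\Big|\int_s^tf_r(W_r+A_r)\,dr\Big|\le C\varepsilon^\theta\int_s^tg_r(W_r+A_r)\,dr+Ckn\varepsilon^{1+3\theta}.$$
Finally, $kn\varepsilon^{1+3\theta}\le k\varepsilon^{1+3\theta}+k\varepsilon^{2\theta}|A|_{s,t}\le C\varepsilon^\theta(\varepsilon+|A|_{s,t})$. ∎

We now sum over scales. Write
$$m_j^b(A;s,t)=\int_s^t(P_j*|b_r|)(W_r+A_r)\,dr .$$

**Theorem 8.** *Let $b\in\mathfrak B$. Almost surely the following statements hold.*

*(i) The limit*
$$I_b(A;s,t)=\lim_{\varepsilon\downarrow0}\int_s^t(\rho_\varepsilon*b_r)(W_r+A_r)\,dr$$
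*exists for all $A\in\mathcal V$, uniformly over $s\le t$ and over $A$ in bounded subsets of $\mathcal V$. On such subsets, $I_b$ is uniformly continuous in $(A,s,t)$, with the supremum norm on $A$.*

*(ii) There is $K$ such that, for all $j\ge0$, $s<t$ and $A\in\mathcal V$,*
$$\Big|I_b(A;s,t)-\int_s^t(\varphi_j*b_r)(W_r+A_r)\,dr\Big|\le K2^{-\theta j}\big(m^b_j(A;s,t)+|A|_{s,t}+2^{-j}\langle A_s\rangle\big).\tag{4.5}$$

*(iii) There is $K$ such that, for all $k\ge0$, $0<\varepsilon\le1$ and $A\in\mathcal V$,*
$$\Big|\int_0^1(\rho_\varepsilon*b_r)(W_r+A_r)\,dr\Big|\le C2^k+K2^{-\theta k}\big(|A|_{0,1}+\langle A_0\rangle\big).\tag{4.6}$$

*Proof.* Treating $b^+$ and $b^-$ separately, we may assume $b\ge0$. Work on the event of Proposition 7 and fix $A,s,t$. No constant below depends on them.

For a kernel $\chi$ with $|\chi|\le C_\chi P$, put
$$F^\chi(y)=\int_s^t(\chi*b_r)(W_r+A_r+y)\,dr .$$
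By Fubini's theorem, $F^{\chi*\tilde\chi}=\chi*F^{\tilde\chi}$. Put
$$S_k=F^{\varphi_k},\qquad U_k=F^{P_k},\qquad V=|A|_{s,t},\qquad v(y)=\langle A_s+y\rangle .$$
By (2.1), $|S_k|\le CU_k\le C2^k$ and $|S_k'|\le C4^k$. Proposition 7, applied to all the paths $A+y$, gives the pointwise bound
$$|S_{k+1}-S_k|\le K2^{-\theta k}(U_k+V+2^{-k}v).\tag{4.7}$$

The main task is to control $U_k$ by a coarser scale. Choose a nonzero Schwartz function $\chi\ge0$ with $\hat\chi$ supported in $[-1,1]$, and put $R=P*\chi$. The inequality $P(y+z)\le2(1+z^2)P(y)$ shows that $C^{-1}P\le R\le CP$. Also $R_k*\varphi_k=R_k$. Since $b\ge0$,
$$U_k\le CF^{R_k}=CR_k*S_k\le CP_k*|S_k|.\tag{4.8}$$

Fix $j\ge0$ and set
$$G=U_j+2^{-\theta j}(V+2^{-j}v),\qquad M_k=\sup_y\frac{|S_k(y)|}{G(y)}<\infty .$$
Let $k\ge j$. The function $P_k*P_j$ is the Poisson kernel of width $2^{-k}+2^{-j}$, so it is at most $2P_j$. Also $P_k*v\le Cv$, because $\int P(z)\langle z\rangle\,dz<\infty$. Thus $P_k*G\le CG$, and (4.8) gives $U_k\le CM_kG$. Inserting this in (4.7),
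$$M_{k+1}\le(1+CK2^{-\theta k})M_k+K2^{-\theta(k-j)},\qquad M_j\le C .$$
It follows that $M_k\le K$, uniformly in $k\ge j\ge0$. Hence $U_k\le KG$, and (4.7) improves to
$$|S_{k+1}-S_k|\le K2^{-\theta k}(U_j+V+2^{-j}v),\qquad k\ge j.\tag{4.9}$$

So $S_k$ converges locally uniformly to a function $S$. Summing (4.9) over $k\ge j$ gives
$$|S-S_j|\le K2^{-\theta j}(U_j+V+2^{-j}v).\tag{4.10}$$
Using (4.9) with $j=0$, and $U_0\le C\le Cv$, we also get
$$|S-S_k|\le K2^{-\theta k}(V+v).\tag{4.11}$$

The function $F^{\rho_\varepsilon}$ is bounded and continuous. Therefore
$$F^{\rho_\varepsilon}=\lim_k\varphi_k*F^{\rho_\varepsilon}=\lim_k\rho_\varepsilon*S_k=\rho_\varepsilon*S .$$
Together with (4.11) and $|S_k|\le C2^k$, this proves (iii). It also gives, for every $k$ and $\varepsilon\le1$,
$$|F^{\rho_\varepsilon}(0)-S(0)|\le C4^k\varepsilon+K2^{-\theta k}(V+\langle A_s\rangle).$$
This proves the uniform convergence in (i), with $I_b(A;s,t)=S(0)$. For fixed $\varepsilon$, the mollified integral is uniformly continuous in $(A,s,t)$, so the limit is too. Finally, (ii) is (4.10) at $y=0$. ∎

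Wherever they exist, these limits are linear in $b$, additive over time intervals, and satisfy $|I_b|\le I_{|b|}$. A path $W+A$ with $A\in\mathcal V$ solves $\mathrm{Eq}(x,b)$ exactly when $A_t=x+I_b(A;0,t)$ for all $t$.

## 5. Proof of Theorem 1

**Lemma 9 (compactness).** *Let $b\in\mathfrak B$. Almost surely the following holds for every $x$. If $X^\varepsilon$ is the classical solution from $x$ with drift $\rho_\varepsilon*b$, then every sequence $\varepsilon_n\to0$ has a subsequence along which $X^{\varepsilon_n}$ converges uniformly to a solution of $\mathrm{Eq}(x,b)$.*

*Proof.* Use Theorem 8 for $b$ and $|b|$. The path $A^\varepsilon=X^\varepsilon-W$ belongs to $\mathcal V$, and by (4.6),
$$|A^\varepsilon|_{0,1}\le\int_0^1(\rho_\varepsilon*|b_r|)(X^\varepsilon_r)\,dr\le C2^k+K2^{-\theta k}\big(|A^\varepsilon|_{0,1}+\langle x\rangle\big).$$
Taking $k$ large shows that $(A^\varepsilon)_{\varepsilon\le1}$ is bounded in $\mathcal V$.

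By Theorem 8(i), $A^\varepsilon_t=x+I_b(A^\varepsilon;0,t)+o(1)$ uniformly in $t$, and the functions $I_b(A^\varepsilon;0,\cdot)$ are equicontinuous. The Arzelà–Ascoli theorem gives a uniformly convergent subsequence. Its limit $A$ lies in $\mathcal V$ by lower semicontinuity of the variation. Continuity of $I_b$ gives $A_t=x+I_b(A;0,t)$. ∎

Given $b\in\mathfrak B$, define
$$g_t=\sum_{j\ge0}(j+1)^{-2}P_j*|b_t| .$$
By (2.1), $g\in\mathfrak B$ and $\|g\|\le2\|b\|$.

**Lemma 10 (comparison).** *Almost surely the following holds for all $x\in\mathbb R$ and $\eta>0$. If $X$ solves $\mathrm{Eq}(x,b)$ and $Y$ solves $\mathrm{Eq}(x,b+\eta g)$, then $X\le Y$. If instead $Y$ solves $\mathrm{Eq}(x,b-\eta g)$, then $Y\le X$.*

*Proof.* Work on the event where Theorem 8 holds for $b$, $|b|$ and $g$. Write $X=W+A$ and $Y=W+B$. In this proof $K$ may also depend on $\eta$, $\sup|A|$ and $\sup|B|$, but not on $j$.

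Consider the first assertion, and suppose that $\sup(X-Y)>0$. For large $j$, put
$$z=2^{-j(1+\theta/2)} .$$
Let $t$ be the first time at which $X-Y=z$, and let $s$ be the last zero of $X-Y$ before $t$. Then $|A-B|\le z\le2^{-j}$ on $[s,t]$. We omit the arguments $s,t$ from $I$ and $m_j^b$, and set
$$\Gamma=I_g(B)\ge0,\qquad m=m_j^b(B),\qquad V=|A|_{s,t}+|B|_{s,t}.$$
Subtracting the two equations gives
$$z+\eta\Gamma=I_b(A)-I_b(B).\tag{5.1}$$

By (2.2), $m_j^b(A)\le Cm$. Since $g\ge(j+1)^{-2}P_j*|b|$, mollifying and passing to the limit gives
$$m\le(j+1)^2\,\Gamma.\tag{5.2}$$

The equations also give $V\le I_{|b|}(A)+I_{|b|}(B)+\eta\Gamma$. By (2.1) and (4.5) for $|b|$,
$$V\le K(m+\Gamma)+K2^{-\theta j}(V+2^{-j}).$$
For large $j$ we can absorb the term in $V$, and obtain
$$V\le K(m+\Gamma+2^{-j}).\tag{5.3}$$

By (2.2), the integrals of $\varphi_j*b$ along $X$ and along $Y$ over $[s,t]$ differ by at most $C2^jzm=C2^{-\theta j/2}m$. Apply (4.5) to $A$ and to $B$, and use (5.3):
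$$|I_b(A)-I_b(B)|\le C2^{-\theta j/2}m+K2^{-\theta j}(m+\Gamma+2^{-j}).$$
Since $2^{-\theta j}2^{-j}=2^{-\theta j/2}z$, equations (5.1) and (5.2) yield
$$z+\eta\Gamma\le K(j+1)^22^{-\theta j/2}(z+\Gamma).$$
This is impossible for large $j$, because $z>0$ and $\Gamma\ge0$.

For the second assertion, define $s,t$ using $Y-X$. Then (5.1) becomes $z+\eta\Gamma=I_b(B)-I_b(A)$, and the rest of the argument is unchanged. ∎

**Proof of Theorem 1(a).** Existence follows from Lemma 9.

Fix $x$ and $\eta\in\{1,\frac12,\frac13,\dots\}$. Let $Y^{n,\pm}$ be the classical solutions from $x$ with drifts $\rho_{1/n}*(b\pm\eta g)$. These drifts have norm at most $3\|b\|$. Put
$$D_\eta(t)=\liminf_{n\to\infty}|Y^{n,+}_t-Y^{n,-}_t| .$$
Proposition 6 and Fatou's lemma give $\mathbb ED_\eta(t)\le C\eta$. Hence, almost surely,
$$\inf_\eta D_\eta(t)=0\quad\text{for every rational }t\in[0,1].\tag{5.4}$$

Work on the event of full probability on which (5.4) and Lemma 10 hold, and Lemma 9 holds for $b$ and for the countably many drifts $b\pm\eta g$. Every subsequence of $Y^{n,\pm}$ has a further subsequence converging to a solution of $\mathrm{Eq}(x,b\pm\eta g)$. By Lemma 10, *every* solution $X$ of $\mathrm{Eq}(x,b)$ therefore satisfies
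$$\limsup_nY_t^{n,-}\le X_t\le\liminf_nY_t^{n,+}.$$
Any two solutions thus differ at time $t$ by at most $D_\eta(t)$, for every $\eta$. By (5.4) and continuity, they coincide.

Uniqueness and Lemma 9 now give uniform convergence of the whole family $X^\varepsilon$. Each $X^\varepsilon$ is adapted, so the limit is adapted.

**Proof of (b).** Existence for all $x$ is Lemma 9. Work on the event where, in addition, uniqueness holds for every rational $x$.

Let $Y$ be any solution from $y\in\mathbb R$, and let $x$ be rational. Suppose that $Y_s=X_s^{x,b}$ for some $s$. Following $X^{x,b}$ up to time $s$ and $Y$ afterwards gives a solution from $x$. By uniqueness, $Y=X^{x,b}$ on $[s,1]$. So the two paths cannot cross.

It follows that $x\mapsto X_t^{x,b}$ is nondecreasing on $\mathbb Q$, and
$$\sup_{x\in\mathbb Q,\,x<y}X^{x,b}_t\le Y_t\le\inf_{x\in\mathbb Q,\,x>y}X_t^{x,b}.$$
For $y$ outside a countable set, the two bounds agree at every rational $t$. They then determine $Y$.

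**Proof of (c).** Apply Proposition 6 to $\rho_\varepsilon*b$ and $\rho_\varepsilon*\tilde b$, then use (a) and Fatou's lemma. ∎

## 6. Proofs of the corollaries

In both corollaries, any solution satisfies $X-W\in\mathcal V$. For Corollary 2 this is because $L_t^X(y)$ is nondecreasing in $t$. It therefore suffices to show that, almost surely, for every $A\in\mathcal V$ the stated drift term along $X=W+A$ is well defined and equals $I_b(A;0,t)$.

**Proof of Corollary 2.** Take $b_t=\nu$, $a=1$ and $q=\infty$. Then (S) reads $H<1/2$.

Apply Theorem 8(i) to $\delta_0$ and the paths $A-y$. Almost surely, for every $A\in\mathcal V$, the functions $\int_0^t\rho_\varepsilon(X_r-y)\,dr$ converge locally uniformly in $(t,y)$. They are the mollifications of the occupation measure of $X$. That measure therefore has a jointly continuous density, which has compact support and equals $L^X_t(y)$ everywhere. Consequently,
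$$\int_0^t(\rho_\varepsilon*\nu)(X_r)\,dr=\int(\rho_\varepsilon*L_t^X)\,d\nu\longrightarrow\int L_t^X\,d\nu .\qquad∎$$

**Proof of Corollary 3.** Take $a=1/p$. Then (S) holds and $b\in\mathfrak B$. By countability, it suffices to fix an integer $N$ and treat the paths with $\sup|X|\le N-1$.

By the Gaussian tail bound, replacing $b$ by $b\,\mathbf 1_{\{|y|\le N\}}$ changes neither the Lebesgue integral nor $I_b$ along these paths. We may thus assume that $b$ is supported in $Q=[0,1]\times[-N,N]$. Since (S) is an open condition, we may then also assume $p,q<\infty$.

Choose $\varepsilon_n\to0$ with $\|b-\rho_{\varepsilon_n}*b\|_{L^qL^p}\le4^{-n}$, and put
$$h=\mathbf 1_Q\Big(|b|+\sum_{n\ge1}2^n|b-\rho_{\varepsilon_n}*b|\Big)\in L^qL^p .$$
For each integer $i\ge0$, outer regularity gives a bounded, relatively open set $O_i\supset\{h>i\}$ in $[0,1]\times\mathbb R$ with $\|\mathbf 1_{O_i\setminus\{h>i\}}\|_{L^qL^p}\le2^{-i}$. The function $\bar h=\sum_i\mathbf 1_{O_i}$ is lower semicontinuous, belongs to $L^qL^p$, and satisfies $\bar h\ge h$ everywhere.

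Lower semicontinuity gives $\bar h\le\liminf_{\varepsilon\to0}\rho_\varepsilon*\bar h$ pointwise. Apply Theorem 8 to $\bar h$ and use Fatou's lemma. Almost surely, for all $A\in\mathcal V$,
$$\int_0^1h(r,X_r)\,dr\le I_{\bar h}(A;0,1)<\infty .$$
For the paths under consideration, this shows that $\int_0^1|b(r,X_r)|\,dr<\infty$ and
$$\int_0^1|b-\rho_{\varepsilon_n}*b|(r,X_r)\,dr\le2^{-n}I_{\bar h}(A;0,1)\longrightarrow0 .$$
Hence $I_b(A;0,t)=\int_0^tb(r,X_r)\,dr$ for all $t$. ∎

## References

[ABLM] S. Athreya, O. Butkovsky, K. Lê, L. Mytnik, *Well-posedness of stochastic heat equation with distributional drift and skew stochastic heat equation*, Comm. Pure Appl. Math. 77 (2024).

[ART] L. Anzeletti, A. Richard, E. Tanré, *Regularisation by fractional noise for one-dimensional differential equations with distributional drift*, Electron. J. Probab. 28 (2023); arXiv:2112.05685.

[BLMa] O. Butkovsky, K. Lê, T. Matsuda, *Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts*, arXiv:2611.16344.

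[BLMy] O. Butkovsky, K. Lê, L. Mytnik, *Stochastic equations with singular drift driven by fractional Brownian motion*, Probab. Math. Phys. 6 (2025), 857–912; arXiv:2302.11937.

[BM] O. Butkovsky, L. Mytnik, *Weak uniqueness for singular stochastic equations*, arXiv:2405.13780.

[CG] R. Catellier, M. Gubinelli, *Averaging along irregular curves and regularisation of ODEs*, Stochastic Process. Appl. 126 (2016).

[D] A. M. Davie, *Uniqueness of solutions of stochastic differential equations*, Int. Math. Res. Not. (2007).

[GG] L. Galeati, M. Gerencsér, *Solution theory of fractional SDEs in complete subcritical regimes*, Forum Math. Sigma 13 (2025), e12.

[GM] P. Gassiat, Ł. Mądry, *Perturbations of singular fractional SDEs*, arXiv preprint, August 2022.

[HR] E. Hess-Childs, K. Rowan, *Sharp pathwise nonuniqueness for additive SDEs*, arXiv:2604.23883.

[HS] J. M. Harrison, L. A. Shepp, *On skew Brownian motion*, Ann. Probab. 9 (1981).

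[NO] D. Nualart, Y. Ouknine, *Regularization of differential equations by fractional noise*, Stochastic Process. Appl. 102 (2002).

[SM] E. Sönmez, Y. Mishura, *Strong uniqueness for fractional stochastic differential equations with sign drift*, arXiv:2610.30889.
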